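\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\Cc{\mathcal{C}}
\def\Fc{\mathcal{F}}
\def\Kc{\mathcal{K}}
\def\Mc{\mathcal{M}}
\def\Oc{\mathcal{O}}
\def\Rc{\mathcal{R}}
\def\Sc{\mathcal{S}}
\def\pen{\mathfrak{p}}
\def\cen{\mathfrak{c}}
\def\Sen{\mathfrak{S}}
\def\Ab{\mathbf{A}}
\def\Eb{\mathbf{E}}
\def\kb{\mathbf{k}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
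\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ann}{Ann}

\title[Symplectic reflection algebras and stable sheaves]
{Symplectic reflection algebras and stable sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a non-abelian Hodge correspondence for symplectic reflection algebras.
For every finite group $G\subset\Sp(V)$ and every parameter, it identifies the
finite dimensional modules with the semistable $G$-equivariant sheaves of finite
length on $V^*$ for which a Bogomolov inequality is an equality.
We deduce that Calogero--Moser spaces are hyperk\"ahler rotations of moduli spaces
of $G$-constellations, and that every projective crepant resolution of $V/G$ is
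such a moduli space. We also prove Etingof's conjecture on the graded Euler form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and notation}

\subsection{Introduction}
The subject of this paper is the category of finite dimensional modules over the
symplectic reflection algebra $H_\kappa$ attached in \cite{EG} to a finite group
$G\subset\Sp(V)$ and a parameter $\kappa=(t,c)$.
These modules have so far been studied one family of groups at a time.
If $\dim V=2$ they are governed by a root system \cite{CBH}.
For the wreath products of cyclic groups, Shan and Vasserot \cite{SV} counted them
by means of a Heisenberg action on the category $\Oc$, which proved a conjecture of
Etingof \cite{E}. Bezrukavnikov and Losev \cite{BL} treated the other wreath products
through quantized quiver varieties. The exceptional Coxeter groups are dealt with in
\cite{LS}, and necessary conditions for complex reflection groups are given in \cite{GGJL}.
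In higher dimension these methods need either a $G$-stable Lagrangian subspace of $V$
or a symplectic resolution of $V/G$, and a general group has neither.
For such a group one knows that, if $t\neq 0$, there are finitely many finite dimensional
simple modules \cite{ES}, and that a given $G$-module extends to $H_\kappa$ for a
Zariski closed set of parameters, a result of Losev \cite[sec.~2.1]{E}.

Here we describe these modules for all $G$ and all $\kappa$.
To the character of a $G$-module $E$ we attach an explicit linear form
$\kappa\mapsto\theta_\kappa(E)$ and an explicit quadratic form $Q_E$ on the space
of parameters. For real $\kappa$, the function $\theta_\kappa$ is a stability
condition for $G$-equivariant sheaves of finite length on $V^*$.
We show that a semistable sheaf with space of sections $E$ satisfies
$Q_E(\kappa,\kappa)\leqslant 0$. Our main result, Theorem \ref{thm:main}, says that
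\emph{the finite dimensional $H_\kappa$-modules form a category equivalent to that
of the semistable sheaves with $Q_E(\kappa,\kappa)=0$}.
The equivalence preserves characters, $\Ext$-algebras and the topology of the moduli
spaces, and complex parameters reduce to real ones.
This is a geometric classification. We do not obtain from it a closed formula for the
number of simple modules of a general group.

The theorem has the following consequences.
First, the parameters for which the $G$-module underlying a simple module extends
to $H_\kappa$ form a linear subspace, whose equations are read off from the character.
This generalizes the equation $\lambda\cdot\alpha=0$ of \cite{CBH} and the hyperplanes
of \cite{EM}. Next, for $t=0$ the algebra $H_\kappa$ is Koszul, up to Morita equivalence,
in the formal neighborhood of each point of the spectrum of its center.
Third, Kronheimer's construction \cite{Kr} extends to all finite subgroups of $\Sp(V)$:
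each Calogero--Moser space is a hyperk\"ahler rotation of a crepant partial resolution
of $V/G$ built from $G$-constellations, and every projective crepant partial resolution
occurs. For wreath products a rotation of the underlying varieties was known from their
description as quiver varieties, see e.g., \cite{Go}.
The realization of all projective crepant resolutions by $G$-constellations is the
symplectic counterpart, in every dimension, of the theorem of Craw--Ishii \cite{CI}
and Yamagishi \cite{Y} for $\SL_3$.
Finally, we prove the conjecture of \cite[sec.~4.2]{E} that the graded Euler form of a wreath product algebra degenerates
only at roots of unity. Gordon and Losev \cite{GL} proved it in the cyclic case, under
some restrictions on the parameters.

The proof is modelled on the arguments of Simpson \cite{Si} for Higgs bundles and of
Verbitsky \cite{V} for hyperholomorphic bundles, with matrices in place of connections.
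If $\dim V>2$ the relations of $H_\kappa$ are not moment map equations, so a priori they
are not preserved by a hyperk\"ahler rotation. The new point is that the condition
behind the PBW theorem for $H_\kappa$ acts as a Bianchi identity.
It yields a Chern--Weil formula, which turns the moment map equation into the full set
of missing relations.

\subsection{Organisation}
Section 2 recalls what we need about symplectic reflection algebras, their Koszul
complexes and the stability of modules.

Section 3 contains the Bogomolov inequality and the construction of the rotation.

Section 4 develops the Hodge theory of the Koszul complex.

Section 5 gives the main theorem and its first consequences.

Section 6 concerns the regular representation, that is, Calogero--Moser spaces and crepant resolutions.

Section 7 proves Etingof's conjecture. It is the only section where $G$ is assumed to be a
wreath product.

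\subsection{Notation}
The ground field is $\CC$. Let $\Rep(\Ab)$ be the category of finite dimensional modules
over an algebra $\Ab$. The $\Ext$-groups are computed in the category of all modules.
The \emph{type} of a module over an algebra containing $\CC G$ is its underlying
$G$-module. We write $\chi_E$ for the character of a $G$-module $E$.
A \emph{metric} on $E$ is a $G$-invariant positive definite Hermitian form.
For an operator $x$ on $E$ we then have the adjoint $x^*$ and the norm $|x|^2=\tr(xx^*)$.
Moduli spaces carry their reduced structure, and topological statements refer to the
classical topology.

\section{Reminder on symplectic reflection algebras}

\subsection{The algebra $H_\kappa$}\label{sec:algebra}
Let $(V,\omega)$ be a symplectic vector space of dimension $2n>0$ and let
$G\subset\Sp(V)$ be a finite subgroup. Since $G$ lies in a maximal compact subgroup,
it commutes with an antilinear map $j:V\to V$ such that
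$$j^2=-1,\quad \omega(ju,jv)=\overline{\omega(u,v)},\quad
\omega(u,ju)>0\ \text{ for } u\neq 0.$$
Fix an orthonormal basis $e_1,\dots,e_{2n}$ for the Hermitian form $\omega(u,jv)$.
The vectors $je_a$ form another orthonormal basis. The tensor
$\sum_a e_a\otimes je_a$ is antisymmetric and does not depend on the basis.

Let $S$ be the set of elements $s\in G$ such that $1-s$ has rank 2.
For $s\in S$ let $p_s$ be the orthogonal projector onto the image of $1-s$, and let $p_1$
be the identity of $V$. Put $S_1=S\cup\{1\}$ and
$\omega_s(u,v)=\omega(p_su,p_sv)$ for $s\in S_1$. A \emph{parameter} is an element
$$\kappa=\sum_{s\in S_1}c_s\,\omega_s\otimes s\in\Lambda^2V^*\otimes\CC G,$$
where $c:S_1\to\CC$ is invariant under conjugation. We write $t=c_1$.
Let $\pen$ be the vector space of parameters. The algebra $H_\kappa$ is the quotient of
$TV\rtimes G$ by the relations
$$uv-vu=\kappa(u,v),\quad u,v\in V.$$
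Its associated graded algebra is $H_0=SV\rtimes G$, see \cite[thm.~1.3]{EG}.
Rescaling $V$ identifies $H_\kappa$ with $H_{\zeta\kappa}$ for $\zeta\in\CC^\times$.
An object of $\Rep(H_0)$ is a $G$-equivariant coherent sheaf of finite length on $V^*$.
We call it simply a \emph{sheaf}.

Let $\kappa\mapsto\kappa^\dag$ be the antilinear involution of $\pen$ which replaces
$c_s$ by $\overline{c_{s^{-1}}}$. We call $\kappa$ \emph{real} if $\kappa^\dag=\kappa$.

\begin{df}\label{df:forms}
For a finite dimensional $G$-module $E$ and $\kappa,\kappa'\in\pen$ we set
$$z_\kappa=nt+\sum_{s\in S}c_s\,s,\qquad \theta_\kappa(E)=\chi_E(z_\kappa),$$
$$Q_E(\kappa,\kappa')=\sum_{s,r\in S_1}c_s\,c'_r\,
\Bigl(\frac{\tr(p_s)\tr(p_r)}{4}-\frac{\tr(p_sp_r)}{2}\Bigr)\,\chi_E(sr),$$
$$N_E=\{\kappa\in\pen\,;\,\theta_\kappa(E)=0,\ Q_E(\kappa,\kappa')=0,\ \forall\kappa'\in\pen\}.$$
\end{df}

The element $z_\kappa$ is central in $\CC G$. Both $\theta_\kappa(E)$ and
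$Q_E(\kappa,\kappa')$ are additive in $E$, and they are real if $\kappa,\kappa'$ are real.
Hence the linear subspace $N_E$ is stable under $\dag$.

\subsection{The Koszul complex}\label{sec:koszul}
For finite dimensional $G$-modules $E$, $E'$ we put
$$\Cc^k(E,E')=\bigl(\Lambda^kV^*\otimes\Hom(E,E')\bigr)^G,\qquad \Cc^k(E)=\Cc^k(E,E).$$
These forms are multiplied by the exterior product and the composition. For instance,
for 1-forms we have $(\phi\psi)(u,v)=\phi(u)\psi(v)-\phi(v)\psi(u)$.
The trace $\Cc^k(E)\to\Lambda^kV^*$ satisfies
$\tr(\alpha\beta)=(-1)^{kl}\tr(\beta\alpha)$ for forms of degrees $k$, $l$.
A parameter $\kappa$ gives an element of $\Cc^2(E)$, denoted by the same symbol.
An $H_\kappa$-module of type $E$ is then an element $\phi\in\Cc^1(E)$ such that
$\phi^2=\kappa$.

\begin{lemma}\label{lem:bianchi}
Let $\kappa\in\pen$.

(a) We have $\kappa\alpha=\alpha\kappa$ for all $\alpha\in\Cc^k(E,E')$.

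(b) For $\phi,\psi\in\Cc^1(E)$ we have
$\tr\bigl((\phi\psi+\psi\phi)\kappa\bigr)=0$ and $\tr(\phi^4)=0$.
\end{lemma}

\begin{proof}
Let $s\in S$ and let $s^*\alpha$ be the pull-back of $\alpha$ by $s:V\to V$.
As $\alpha$ is invariant, we have $s\circ\alpha=(s^*\alpha)\circ s$.
The form $s^*\alpha-\alpha$ vanishes on $V^s$, so it lies in the ideal generated by the
linear forms which factor through $p_s$. This ideal is killed by $\omega_s$, because
$p_s$ has rank 2. Part $(a)$ follows. Next, we have
$\tr(\phi\psi\kappa)=-\tr(\psi\kappa\phi)=-\tr(\psi\phi\kappa)$ and
$\tr(\phi\,\phi^3)=-\tr(\phi^3\phi)$, whence $(b)$.
\end{proof}

Let $M=(E,\phi)$ and $M'=(E',\phi')$ be objects of $\Rep(H_\kappa)$.
By Lemma \ref{lem:bianchi}$(a)$ the formula
$$d\alpha=\phi'\alpha-(-1)^k\alpha\phi,\quad\alpha\in\Cc^k(E,E'),$$
defines a differential. The resulting complex is $\Hom_{H_\kappa}(K(M),M')$, where
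$K(M)=H_\kappa\otimes_{\CC G}(\Lambda^\bullet V\otimes M)$ has the differential
$$h\otimes v_1\cdots v_k\otimes m\mapsto\sum_i(-1)^{i-1}
\bigl(hv_i\otimes v_1\cdots\widehat{v_i}\cdots v_k\otimes m-
h\otimes v_1\cdots\widehat{v_i}\cdots v_k\otimes v_im\bigr).$$
The complex $K(M)$ is a projective resolution of $M$, since its associated graded is the
usual Koszul resolution of $E$ over $H_0$. The cap product with a form is a map
$K(M)\to K(M')$. In this way the complexes $\Cc^\bullet(E,E')$, with their products, form a
dg category which computes $\RHom_{H_\kappa}$.
Passing to the associated graded shows also that $\Ext^i_{H_\kappa}(M,H_\kappa)$ is zero
for $i\neq 2n$ and has dimension $\dim M$ for $i=2n$.

\subsection{Stability}\label{sec:stability}
Let $\rho$ be a real parameter. A module $M\in\Rep(H_\kappa)$ is
\emph{$\rho$-semistable} if $\theta_\rho(M)=0$ and $\theta_\rho(M')\leqslant 0$ for each
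submodule $M'$. It is \emph{$\rho$-stable} if moreover $M\neq 0$ and the inequality is strict
for $M'\neq 0,M$. It is \emph{$\rho$-polystable} if it is a direct sum of $\rho$-stable modules.
A semistable module is an iterated extension of stable ones. Note that $0$-stable means simple,
and that a simple module $M$ is $\rho$-stable whenever $\theta_\rho(M)=0$.

The $\rho$-polystable $H_\kappa$-modules of type $E$ are the points of a variety
$\Mc^\rho(\kappa,E)$, which is projective over the affine variety $\Mc^0(\kappa,E)$,
see \cite{Ki}. To construct it, one replaces $\theta_\rho$ by a rational weight having the
same signs on all $G$-submodules of $E$.

Given a metric on $E$, let $U(E)$ be the group of unitary elements of $\Aut_G(E)$, and set
$$\mu(\phi)=\sum_a\,[\phi(e_a)^*,\phi(e_a)],\quad\phi\in\Cc^1(E).$$

\begin{prop}\label{prop:king}
The natural map
$$\{\phi\in\Cc^1(E)\,;\,\phi^2=\kappa,\ \mu(\phi)=2z_\rho\}/U(E)\to\Mc^\rho(\kappa,E)$$
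is a homeomorphism. Each such $\phi$ is $\rho$-polystable. It is $\rho$-stable if and only if
$E\neq 0$ is not the orthogonal sum of two nonzero submodules.
\end{prop}

This is the Kempf--Ness theorem for the McKay quiver of $(G,V)$.
See \cite[sec.~6]{Ki}, and e.g., \cite{HW} for weights which are not rational.

\section{The Bogomolov inequality and the rotation}

In this section $E$ is a $G$-module with a metric.

\subsection{The quaternionic structure}
For $\alpha\in\Cc^k(E)$ we define
$$\alpha^\dag(u_1,\dots,u_k)=\alpha(ju_1,\dots,ju_k)^*.$$
On parameters this agrees with the involution of Section \ref{sec:algebra}.
For $\phi\in\Cc^1(E)$ and $\alpha,\beta\in\Cc^2(E)$ we set
$$F(\phi)=\phi\phi^\dag+\phi^\dag\phi,\qquad
\Lambda\alpha=\frac12\sum_a\alpha(e_a,je_a),$$
$$Q(\alpha,\beta)=\frac18\sum_{a,b}\tr(\alpha\beta)(e_a,je_a,e_b,je_b).$$
The bilinear form $Q$ is symmetric, and $Q(\alpha,\beta)$ depends only on the 4-form
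$\tr(\alpha\beta)$.

\begin{lemma}\label{lem:linear}
(a) For $\phi,\psi\in\Cc^1(E)$ we have $\phi^{\dag\dag}=-\phi$ and
$(\phi\psi)^\dag=-\psi^\dag\phi^\dag$. Further $F(\phi)^\dag=F(\phi)$ and
$\Lambda F(\phi)=\mu(\phi)$.

(b) If $\alpha\in\Cc^2(E)$ and $\Lambda\alpha=0$, then
$Q(\alpha,\alpha^\dag)=-\frac12\sum_{a,b}|\alpha(e_a,e_b)|^2$.

(c) For $\kappa,\kappa'\in\pen$ we have $\Lambda\kappa=z_\kappa$ and
$Q(\kappa,\kappa')=Q_E(\kappa,\kappa')$.
\end{lemma}

\begin{proof}
The first three formulas of $(a)$ follow from the definitions.
Since $\phi^\dag(je_a)=-\phi(e_a)^*$, we have
$$F(\phi)(e_a,je_a)=[\phi(e_a)^*,\phi(e_a)]+[\phi(je_a)^*,\phi(je_a)].$$
This gives the last one, because $\mu$ does not depend on the orthonormal basis.

Next, expand $(\alpha\beta)(e_a,je_a,e_b,je_b)$ in six terms and sum over $a$, $b$.
Two of the terms give $4\,\Lambda\alpha\,\Lambda\beta$ each. As $\sum_ae_a\otimes je_a$
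is antisymmetric, each of the four others gives
$-\sum_{a,b}\alpha(e_a,e_b)\beta(je_a,je_b)$. Thus
\begin{equation}\label{eq:Q}
Q(\alpha,\beta)=\tr(\Lambda\alpha\,\Lambda\beta)
-\frac12\sum_{a,b}\tr\bigl(\alpha(e_a,e_b)\,\beta(je_a,je_b)\bigr).
\end{equation}
Part $(b)$ follows, because $\alpha^\dag(je_a,je_b)=\alpha(e_a,e_b)^*$.
Part $(c)$ follows from (\ref{eq:Q}) and the identities
$$\Lambda\omega_s=\tfrac12\tr(p_s),\qquad
\sum_{a,b}\omega_s(e_a,e_b)\,\omega_r(je_a,je_b)=\tr(p_sp_r).\qedhere$$
\end{proof}

\subsection{The inequality}
The next proposition is the key step of the paper.

\begin{prop}\label{prop:bogomolov}
Let $\kappa,\rho\in\pen$ with $\rho$ real, and let $M=(E,\phi)$ be an $H_\kappa$-module.

(a) We have $\kappa\in N_E$.

(b) If $M$ is $\rho$-semistable then $Q_E(\rho,\rho)\leqslant 0$.

(c) If $\mu(\phi)=2z_\rho$ and $Q_E(\rho,\rho)=0$, then $F(\phi)=2\rho$ and $\rho\in N_E$.
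\end{prop}

\begin{proof}
Write $F=F(\phi)$. Since $\kappa=\phi^2$, Lemma \ref{lem:bianchi}$(b)$ gives
\begin{equation}\label{eq:orth}
Q(\kappa,\kappa')=Q(F,\kappa')=0,\quad\forall\kappa'\in\pen.
\end{equation}
The operator $z_\kappa=\Lambda(\phi^2)$ is a sum of commutators, so
$\theta_\kappa(E)=0$. This proves $(a)$.

For $\lambda\in\CC$, Lemma \ref{lem:linear}$(a)$ yields
$$(\phi+\lambda\phi^\dag)^2=\kappa+\lambda F-\lambda^2\kappa^\dag.$$
The square of this 2-form has trace zero by Lemma \ref{lem:bianchi}$(b)$.
Taking the coefficient of $\lambda^2$ and using (\ref{eq:orth}), we get
\begin{equation}\label{eq:FF}
Q(F,F)=2\,Q(\kappa,\kappa^\dag)=0.
\end{equation}
Now assume that $\mu(\phi)=2z_\rho$ and put $D=F-2\rho$. Then $D^\dag=D$ and
$\Lambda D=0$. By (\ref{eq:orth}), (\ref{eq:FF}) and Lemma \ref{lem:linear} we have
\begin{equation}\label{eq:chernweil}
4\,Q_E(\rho,\rho)=Q(D,D)=-\frac12\sum_{a,b}|D(e_a,e_b)|^2.
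\end{equation}
With Proposition \ref{prop:king}, this proves $(b)$ for stable modules. The general case
follows because $Q_E$ is additive in $E$.
Finally, if $Q_E(\rho,\rho)=0$ then $D=0$ by (\ref{eq:chernweil}). Hence
$Q_E(\rho,\kappa')=0$ for all $\kappa'$ by (\ref{eq:orth}), and
$2\theta_\rho(E)=\tr\mu(\phi)=0$. This proves $(c)$.
\end{proof}

\subsection{The rotation}
Let $\rho,\kappa_1,\kappa_2$ be real parameters and put $\kappa=\kappa_1+i\kappa_2$.

\begin{df}
A \emph{harmonic $(\rho,\kappa)$-module} is a $G$-module $E$ with a metric and an element
$\phi\in\Cc^1(E)$ such that $\phi^2=\kappa$ and $F(\phi)=2\rho$.
Its \emph{rotation} is the same space $E$ with the element $(\phi-\phi^\dag)/\sqrt2$.
\end{df}

\begin{prop}\label{prop:rotation}
(a) The rotation is a bijection from harmonic $(\rho,\kappa)$-modules to harmonic
$(\kappa_1,-\rho+i\kappa_2)$-modules.

(b) If $\rho,\kappa\in N_E$ then it induces a homeomorphism
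$$\Mc^\rho(\kappa_1+i\kappa_2,E)\to\Mc^{\kappa_1}(-\rho+i\kappa_2,E)$$
which identifies the stable loci.
\end{prop}

\begin{proof}
For any $\phi\in\Cc^1(E)$ put $\psi=(\phi-\phi^\dag)/\sqrt2$.
Then $\psi^\dag=(\phi+\phi^\dag)/\sqrt2$ and $\phi=(\psi+\psi^\dag)/\sqrt2$.
Lemma \ref{lem:linear}$(a)$ gives
$$\psi^2=-\tfrac12F(\phi)+\tfrac12\bigl(\phi^2-(\phi^2)^\dag\bigr),\qquad
F(\psi)=\phi^2+(\phi^2)^\dag.$$
The first term of $\psi^2$ is fixed by $\dag$ and the second one changes sign.
Hence the equations $\phi^2=\kappa$, $F(\phi)=2\rho$ are equivalent to
$\psi^2=-\rho+i\kappa_2$, $F(\psi)=2\kappa_1$. This is $(a)$.

In $(b)$ we have $\rho,\kappa_1\in N_E$. So, by Propositions \ref{prop:king} and
\ref{prop:bogomolov}$(c)$, each of the two moduli spaces is the quotient by $U(E)$ of the
corresponding set of harmonic modules. The map $\phi\mapsto\psi$ is $\RR$-linear and
commutes with $U(E)$, so it induces a homeomorphism. An orthogonal decomposition of $E$
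is preserved by $\phi$ if and only if it is preserved by $\psi$. Thus the stable loci correspond.
\end{proof}

\section{The Hodge theory of the Koszul complex}

Fix $\rho$ and $\kappa$ as above.

\subsection{The K\"ahler identities}
Let $(E,\phi)$ and $(E',\phi')$ be harmonic $(\rho,\kappa)$-modules.
The space $\Cc^\bullet(E,E')$ has a natural Hermitian form.
Let $d$ be the differential of Section \ref{sec:koszul}, and let $d'$ be the operator
defined in the same way from $\phi^\dag$ and $\phi'^\dag$.
Let $L$ be the multiplication by $\omega$. We write $\{\,,\}$ for the anticommutator.

\begin{lemma}\label{lem:kahler}
(a) We have $d^2=d'^2=\{d,d'\}=0$.

(b) We have $[L,d^*]=d'$ and $[L,d'^*]=-d$.

(c) We have $\{d',d^*\}=0$ and $\{d,d^*\}=\{d',d'^*\}$.
The latter operator, denoted by $\Delta$, commutes with $L$.
\end{lemma}

\begin{proof}
The three operators in $(a)$ are the commutators with $\kappa$, $-\kappa^\dag$ and $2\rho$.
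They vanish by Lemma \ref{lem:bianchi}$(a)$.

For $u\in V$, let $\Phi(u)$ be the operator $x\mapsto\phi'(u)x-x\phi(u)$ on $\Hom(E,E')$.
Define $\Phi^\dag(u)$ similarly. Let $\iota_a$ be the contraction with $e_a$. We have
$$d^*=\sum_a\iota_a\,\Phi(e_a)^*=-\sum_a\iota_a\,\Phi^\dag(je_a).$$
Now $[L,\iota_a]$ is the multiplication by $-\omega(e_a,\bullet)$, and the linear forms
$\omega(e_a,\bullet)$ are the basis dual to $(je_a)$. Thus $[L,d^*]=d'$.
Replacing $\phi$, $\phi'$ by $\phi^\dag$, $\phi'^\dag$ we get the second formula of $(b)$.

Finally, parts $(a)$, $(b)$ and the relation $[L,d]=0$ give
$$\begin{gathered}
0=[L,(d^*)^2]=\{d',d^*\},\qquad
0=[L,\{d^*,d'^*\}]=\{d',d'^*\}-\{d,d^*\},\\
[L,\{d,d^*\}]=\{d,d'\}=0.
\end{gathered}$$
This proves $(c)$.
\end{proof}

\subsection{Formality}
Let $\Cc(\rho,\kappa)$ be the dg category whose objects are the harmonic
$(\rho,\kappa)$-modules and whose complexes of morphisms are the complexes
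$(\Cc^\bullet(E,E'),d)$.

\begin{prop}\label{prop:formal}
(a) The dg category $\Cc(\rho,\kappa)$ is formal.

(b) It is quasi-equivalent to $\Cc(\kappa_1,-\rho+i\kappa_2)$, by a quasi-equivalence
which is the rotation on objects.

(c) For harmonic modules $M$, $M'$ and $0\leqslant k\leqslant n$, the map
$$L^k:\Ext^{n-k}_{H_\kappa}(M,M')\to\Ext^{n+k}_{H_\kappa}(M,M')$$ is invertible.
\end{prop}

\begin{proof}
We use the argument of \cite{DGMS}. The operators $d$, $d'$ vanish on $\Ker\Delta$.
By Lemma \ref{lem:kahler}, on any other eigenspace of $\Delta$ the operators
$d,d',d^*,d'^*$ satisfy the relations of the Clifford algebra of a nondegenerate quadratic form.
So this eigenspace is a direct sum of subspaces with a basis $x,dx,d'x,dd'x$, where $x$
is homogeneous. Therefore, for $a,b\in\CC$ with $a\neq 0$, the inclusion and the projection
$$(\Cc^\bullet,\,ad+bd')\longleftarrow(\Ker d',\,ad)\longrightarrow
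\bigl(H^\bullet(\Cc^\bullet,d'),\,0\bigr)$$
are quasi-isomorphisms. They respect the products, since $d'$ is a derivation.
The case $(a,b)=(1,0)$ gives $(a)$. For $(a,b)=(1,-1)/\sqrt2$ the left hand side is the
Koszul complex of the rotated modules, and the right hand side is unchanged.
This gives $(b)$.

The operators $L$, $L^*$ generate the usual action of $\mathfrak{sl}_2$ on
$\Lambda^\bullet V^*$, in which $\Lambda^iV^*$ has weight $i-n$.
They preserve $\Ker\Delta=\Ext^\bullet_{H_\kappa}(M,M')$. This proves $(c)$.
\end{proof}

\section{Finite dimensional modules and stable sheaves}

\subsection{The correspondence}
We first attach a real parameter to a complex one.

\begin{df}
A \emph{real form} of $\kappa\in\pen$ is a parameter
$\rho=\frac12\bigl(\zeta\kappa+(\zeta\kappa)^\dag\bigr)$, with $\zeta\in\CC^\times$, such that
for every finite dimensional $G$-module $E$ we have
$$\theta_\rho(E)=0\Rightarrow\theta_\kappa(E)=0,\qquad
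\rho\in N_E\Rightarrow\kappa\in N_E.$$
\end{df}

Each $E$ excludes at most two real lines of values of $\zeta$, so real forms exist.
A real parameter is a real form of itself.

For a real parameter $\rho$, let $\Sc(\rho)$ be the category of $\rho$-semistable sheaves
whose type $E$ satisfies $Q_E(\rho,\rho)=0$. By Proposition \ref{prop:bogomolov}$(b)$,
a $\rho$-semistable sheaf lies in $\Sc(\rho)$ if and only if all its stable factors do.
Here is our main result.

\begin{thm}\label{thm:main}
Let $G\subset\Sp(V)$ be any finite subgroup, let $\kappa$ be any parameter and let $\rho$
be a real form of $\kappa$.

(a) There is an equivalence of categories $\Rep(H_\kappa)\to\Sc(\rho)$,
$M\mapsto\Fc_M$, which preserves the types. In particular, the finite dimensional simple
$H_\kappa$-modules are in bijection with the $\rho$-stable sheaves whose type $E$
satisfies $Q_E(\rho,\rho)=0$.

(b) If $Q_E(\rho,\rho)=0$, it induces a homeomorphism $\Mc^0(\kappa,E)\to\Mc^\rho(0,E)$.

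(c) For semisimple modules $M$, $M'$ there are isomorphisms
$$\Ext^\bullet_{H_\kappa}(M,M')\simeq\Ext^\bullet_{H_0}(\Fc_M,\Fc_{M'})$$
compatible with the products. The dg algebra $\REnd_{H_\kappa}(M)$ is formal, and
the multiplication by $\omega^k$ is an isomorphism
$\Ext^{n-k}_{H_\kappa}(M,M')\to\Ext^{n+k}_{H_\kappa}(M,M')$.
\end{thm}

\begin{proof}
\emph{Case 1: $\kappa=\rho$ is real.}
By Propositions \ref{prop:king} and \ref{prop:bogomolov}, the modules underlying
harmonic $(0,\rho)$-modules are exactly the semisimple objects of $\Rep(H_\rho)$.
Likewise, the sheaves underlying harmonic $(\rho,0)$-modules are exactly the polystable
objects of $\Sc(\rho)$, see (\ref{eq:chernweil}).
By Proposition \ref{prop:formal} the dg categories $\Cc(0,\rho)$ and $\Cc(\rho,0)$ are formal
and quasi-equivalent, and $(c)$ holds.

By Section \ref{sec:koszul}, their triangulated hulls are the full triangulated subcategories
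of the derived categories of $H_\rho$ and $H_0$ generated by these objects.
Hence these subcategories are equivalent. The equivalence identifies the closures of the
two sets of generators under extensions, which are $\Rep(H_\rho)$ and $\Sc(\rho)$.
It preserves the types of the generators, hence of all objects. This proves $(a)$.

If $\rho\in N_E$, part $(b)$ is Proposition \ref{prop:rotation}$(b)$. Otherwise both spaces
are empty by Proposition \ref{prop:bogomolov}.

\emph{Case 2: $\kappa$ is arbitrary.}
Write $i\zeta\kappa=\rho'+i\rho$ with $\rho'$ real. Rescaling $V$, we may assume that
$\kappa=\rho'+i\rho$. The rotation takes harmonic $(0,\kappa)$-modules to harmonic
$(\rho',i\rho)$-modules.

If $E$ is the type of any object of $\Rep(H_{i\rho})$, then $\rho\in N_E$.
So $\kappa\in N_E$, hence $\rho'\in N_E$. Thus $\theta_{\rho'}$ vanishes on
$\Rep(H_{i\rho})$, and in this category $\rho'$-stable means simple. Moreover, by
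Proposition \ref{prop:bogomolov}$(c)$, each semisimple object underlies a harmonic
$(\rho',i\rho)$-module. The argument of Case 1 now gives an equivalence
$\Rep(H_\kappa)\to\Rep(H_{i\rho})$ which preserves the types and the $\Ext$-algebras,
and homeomorphisms
$$\Mc^0(\kappa,E)\to\Mc^{\rho'}(i\rho,E)=\Mc^0(i\rho,E).$$
Since $H_{i\rho}\simeq H_\rho$, it remains to compose with Case 1.
The last two claims of $(c)$ are Proposition \ref{prop:formal} for $\Cc(0,\kappa)$.
\end{proof}

\begin{cor}
If $t\neq 0$, each stable sheaf in $\Sc(\rho)$ admits a grading in which $V$ has degree 1
and $G$ has degree 0. In particular it is supported at the origin.
\end{cor}

\begin{proof}
The category $\Rep(H_\kappa)$ has finitely many simple objects by \cite{ES}.
So, if $Q_E(\rho,\rho)=0$, the variety $\Mc^\rho(0,E)$ is finite and the dilations act
trivially on it. For a stable sheaf $(E,\phi)$, the stabilizer of $\phi$ in
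$\Aut_G(E)\times\CC^\times$ is therefore an extension of $\CC^\times$ by the scalars.
It is a torus, and a splitting gives the grading.
\end{proof}

\begin{ex}
Let $G=\Sen_3$ and $V=\mathfrak h\oplus\mathfrak h^*$, where $\mathfrak h$ is the reflection
representation. Let $c$ be the value of the parameter on the transpositions.
Consider the graded sheaf which is $\mathfrak h$ in degree 0 and the space of coinvariants
$(V\otimes\mathfrak h)_G=\CC^2$ in degree 1. Its type $E$ has
$$\theta_\kappa(E)=8t+6c,\qquad Q_E(\kappa,\kappa)=\tfrac12(4t+3c)^2.$$
For $t=1$ and $c=-4/3$ it is stable, because $\theta_\kappa$ takes the value $-2$ on the
trivial module. It corresponds to the well-known simple module of dimension 4.
\end{ex}

\subsection{The parameters of a simple module}

\begin{cor}\label{cor:linear}
Assume that $E$ is the type of a simple $H_\kappa$-module for some $\kappa$.

(a) The algebra $H_{\kappa'}$ has a module of type $E$ if and only if $\kappa'\in N_E$.

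(b) The form $Q_E$ is negative semidefinite on the space of real parameters $\rho$ such
that $\theta_\rho(E)=0$.
\end{cor}

\begin{proof}
Part $(b)$ and the necessity in $(a)$ follow from Proposition \ref{prop:bogomolov}.
Let $\kappa'=\kappa_1+i\kappa_2\in N_E$, with $\kappa_1$, $\kappa_2$ real, and let $\rho$ be a real
form of $\kappa$. By the proof of Theorem \ref{thm:main} there is a simple
$H_{i\rho}$-module of type $E$. It is $\kappa_2$-stable. So Proposition \ref{prop:rotation}
gives a simple $H_{-\kappa_2+i\rho}$-module of type $E$. After a rescaling it becomes a
simple $H_{\rho+i\kappa_2}$-module, which is $(-\kappa_1)$-stable.
A second rotation gives a $\rho$-stable $H_{\kappa_1+i\kappa_2}$-module of type $E$.
\end{proof}

Considering composition factors, we deduce that for an arbitrary $G$-module $E$ the set of
parameters for which $E$ extends to $H_\kappa$ is a finite union of linear subspaces.

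\subsection{The local structure for $t=0$}
If $t=0$, the algebra $H_\kappa$ is a finite module over its center \cite{EG}.

\begin{cor}\label{cor:koszul}
Assume that $t=0$. The completion of $H_\kappa$ at any maximal ideal of its center is
Morita equivalent to the completion of a Koszul algebra.
\end{cor}

\begin{proof}
Let $B$ be the basic algebra of this completion and let $\kb$ be the quotient of $B$ by
its radical. Let $M$ be the sum of the simple $H_\kappa$-modules killed by the maximal ideal.
By Theorem \ref{thm:main}$(c)$, the dg algebra $\REnd_B(\kb)\simeq\REnd_{H_\kappa}(M)$ is
quasi-isomorphic to its cohomology $\Eb$.
Koszul duality for complete augmented algebras \cite[app.~A]{VdB} gives
$B\simeq\REnd_\Eb(\kb)$. The cohomology of the right hand side is the product of the
groups $\Ext^{i,l}_\Eb(\kb,\kb)$, placed in degree $i-l$, where $l$ is the internal degree.
Hence these groups vanish for $i\neq l$. So $\Eb$ is Koszul and $B$ is the completion of its
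Koszul dual.
\end{proof}

\section{Calogero--Moser spaces and crepant resolutions}

\subsection{The regular representation}
In this section $E=\CC G$. Let $\cen\subset\pen$ be the hyperplane $t=0$. We denote its
elements by $c$. For $s,r\in S$ we have $\chi_E(s)=0$, and $\chi_E(sr)=0$ unless $r=s^{-1}$.
In the latter case the coefficient of $\chi_E(sr)$ in Definition \ref{df:forms} is zero.
Therefore
\begin{equation}\label{eq:regular}
N_{\CC G}=\cen.
\end{equation}

The \emph{Calogero--Moser space} $Z_c$ is the spectrum of the center of $H_c$.
We recall the following facts from \cite[thms.~1.5, 1.7, 3.7]{EG}, see also \cite[sec.~5.3]{E}.
The variety $Z_c$ is irreducible, normal and of dimension $2n$. Its smooth locus is the
Azumaya locus of $H_c$, and it parametrizes the simple modules of dimension $|G|$.
These modules have type $\CC G$, and $Z_c$ is their closure in $\Mc^0(c,\CC G)$.

A sheaf of type $\CC G$ is called a \emph{$G$-constellation}. The structure sheaf of a
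free orbit is a simple $G$-constellation. For a real $c\in\cen$, let $Y_c$ be the closure of
the set of free orbits in $\Mc^c(0,\CC G)$. It is projective and birational over
$X=V^*/G\simeq V/G$. A \emph{crepant partial resolution} of $X$ is a projective birational
morphism $Y\to X$ such that $Y$ is normal and the volume form of $V^*$ has neither zeros nor
poles in codimension one on $Y$.

\begin{thm}\label{thm:CM}
Let $c\in\cen$ be real.

(a) The stable locus of $\Mc^c(0,\CC G)$ is smooth and irreducible, and its closure is $Y_c$.

(b) The rotation is a homeomorphism $Z_c\to Y_c$. It takes the smooth locus of $Z_c$ onto
the stable locus.

(c) The normalization of $Y_c$ is a crepant partial resolution of $X$. It is homeomorphic to $Y_c$.
\end{thm}

\begin{proof}
By (\ref{eq:regular}) and Theorem \ref{thm:main} we have a homeomorphism
$\Mc^0(c,\CC G)\to\Mc^c(0,\CC G)$ which takes the smooth locus of $Z_c$ onto the stable
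locus $Y^{st}$. Thus $Y^{st}$ is connected and has dimension $2n$ at each point.
The tangent space of the moduli scheme at a stable sheaf $\Fc_M$ is
$\Ext^1(\Fc_M,\Fc_M)\simeq\Ext^1(M,M)$. It has dimension $2n$, because $M$ lies over a smooth
Azumaya point. Hence $Y^{st}$ is smooth and irreducible. It contains the free orbits as an
open subset. Taking closures we get $(a)$ and $(b)$.

Now we prove $(c)$. The variety $Y_c\setminus Y^{st}$ is homeomorphic to the singular locus
of $Z_c$, so it has codimension at least 2. The formula
$(\alpha,\beta)\mapsto\tr\Lambda(\alpha\beta)$ on $\Cc^1(E)$ vanishes on a pair consisting
of a cocycle and a coboundary. So it defines a regular 2-form on $Y^{st}$.
On the free orbits, it is a nonzero constant multiple of the symplectic form of $V^*$.

To check that this form is nondegenerate, identify a tangent space with
$\Ker\Delta\subset\Cc^1(E)$. For $x\in\Cc^0(E)$ and $\alpha\in\Cc^1(E)$ we have
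$(dx)^\dag=-d'(x^*)$ and $(d\alpha)^\dag=-d'(\alpha^\dag)$.
Thus the antiunitary map $\dag$ takes the harmonic 1-forms for $d$ to the harmonic
1-forms for $d'$. By Lemma \ref{lem:kahler}$(c)$ it preserves $\Ker\Delta$. Since
$$\tr\Lambda(\alpha\alpha^\dag)=-\sum_a|\alpha(e_a)|^2,$$
the form is nondegenerate. Its top power shows that the normalization of $Y_c$ is crepant.

Finally, as $Z_c$ is normal, each of its points has a basis of neighborhoods whose smooth
loci are connected. By $(b)$ the variety $Y_c$ is unibranch, so its normalization map is a
homeomorphism.
\end{proof}

\begin{rk}
The map $\dag$ makes $\Cc^1(E)$ a quaternionic Hermitian space, with hyperk\"ahler moment
map $(\mu(\phi),\Lambda(\phi^2))$. The manifold $Y^{st}$ lies in the smooth part of the
hyperk\"ahler quotient by $U(E)$, and we have just seen that its tangent spaces are
quaternionic. Hence it is hyperk\"ahler, and the smooth locus of $Z_c$ is the same manifold
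with another of its complex structures. For $n=1$ this is the construction of \cite{Kr}.
If $c$ is not real, Theorem \ref{thm:main} still gives a homeomorphism $Z_c\to Y_\rho$ for any
real form $\rho$ of $c$.
\end{rk}

\subsection{All crepant resolutions}
We need some facts about the strata of codimension 2 in $X$.
Let $\Kc$ be the set of the pointwise stabilizers of the subspaces $(V^*)^s$, $s\in S$.
Each $K\in\Kc$ is a finite subgroup of $\SL_2$, and $S$ is the disjoint union of the sets
$K\setminus\{1\}$. Let $X^\circ\subset X$ be the open set of orbits whose stabilizer is
trivial or lies in $\Kc$. Let $\tilde X$ be the variety of \emph{$G$-clusters} over $X^\circ$,
i.e., of the quotients of $SV$ of type $\CC G$ supported on these orbits.

Near a point with stabilizer $K$, the map $\tilde X\to X^\circ$ is the product of
$\CC^{2n-2}$ and the minimal resolution of $\CC^2/K$, see \cite{IN}.
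The components $C_{K,\chi}$ of the fiber are labelled by the nontrivial simple
$K$-modules $\chi$. The tautological bundle attached to a simple $K$-module $\chi'$ has
degree $\delta_{\chi,\chi'}$ on $C_{K,\chi}$, see \cite{GV}.
Finally, by \cite{IR} the crepant exceptional divisors over $X$ are in bijection with the conjugacy
classes in $S$, and all of them appear on $\tilde X$.

\begin{thm}\label{thm:crepant}
(a) Every crepant partial resolution $Y$ of $X$ is the normalization of $Y_c$ for some
real $c\in\cen$.

(b) If $Y$ is smooth, we can choose $c$ so that all $c$-semistable $G$-constellations are
stable and $Y\simeq\Mc^c(0,\CC G)$.
\end{thm}

\begin{proof}
Since the class group of $X$ is finite, there is an ample $\QQ$-Cartier divisor $D$ on $Y$
supported on the exceptional divisors. Over the generic point of a stratum of codimension 2,
the variety $Y$ is a crepant partial resolution of a rational double point, so it is dominated
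by the minimal resolution. Removing from $X^\circ$ a closed subset of codimension at least 3,
we get a morphism $\tilde X\to Y$. Let $d(K,\chi)\geqslant 0$ be the degree of the pull-back of
$D$ on $C_{K,\chi}$. It depends only on the conjugacy class of the pair $(K,\chi)$.

There is a unique $c\in\cen$ such that, for all $K\in\Kc$ and all nontrivial $\chi$, we have
$$[G:K]\sum_{s\in K\setminus\{1\}}c_s\,\chi(s)=-d(K,\chi).$$
Indeed, a central element of $\CC K$ in which 1 has coefficient zero may have arbitrary traces on
the nontrivial simple modules, and it is determined by them.
The parameter $c$ is real and $\theta_c$ takes rational values.
The formula for an induced character gives
\begin{equation}\label{eq:theta}
\theta_c(\Ind_K^G\chi)=-d(K,\chi).
\end{equation}

A $G$-cluster over a point with stabilizer $K$ is induced from a $K$-cluster, and its
submodules are induced from the submodules of the latter. A proper submodule of a $K$-cluster
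does not contain the trivial $K$-module. By (\ref{eq:theta}), all the points of $\tilde X$ are
therefore $c$-semistable. We get a morphism $\tilde X\to Y'$, where $Y'$ is the
normalization of $Y_c$.

For a simple $G$-module $\sigma$ let $\Rc_\sigma$ be the tautological bundle on $\tilde X$.
The ample $\QQ$-line bundle of the GIT quotient pulls back to
$\bigotimes_\sigma\det(\Rc_\sigma)^{-\theta_c(\sigma)}$.
By Frobenius reciprocity and (\ref{eq:theta}), its degree on $C_{K,\chi}$ is $d(K,\chi)$.
Represent it by an exceptional $\QQ$-divisor $D'$ on $Y'$.
The pull-backs of $D$ and $D'$ to $\tilde X$ are exceptional and have the same degrees on
all the curves $C_{K,\chi}$. Since the intersection form is negative definite, they are equal.
Call this divisor $\tilde D$.

The varieties $Y$ and $Y'$ are crepant, the latter by Theorem \ref{thm:CM}.
So all their prime divisors appear on $\tilde X$. For $m$ sufficiently divisible we get
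$$H^0(Y,mD)=H^0(\tilde X,m\tilde D)=H^0(Y',mD')$$
as subspaces of the function field. As $D$ and $D'$ are ample, we have $Y\simeq Y'$.
This proves $(a)$.

Now assume that $Y$ is smooth. Then all crepant divisors appear on $Y$, and they are Cartier.
The linear map $D\mapsto c$ is injective, and its source has dimension $\dim\cen$.
So the image of the ample cone is Zariski dense in $\cen$.
By \cite{GK}, the existence of $Y$ implies that $Z_c$ is smooth for Zariski generic $c$.
Choose $D$ such that $Z_c$ is smooth. Then all simple $H_c$-modules have dimension $|G|$,
so $\Mc^0(c,\CC G)$ consists of simple modules. By Theorems \ref{thm:main} and \ref{thm:CM},
the variety $\Mc^c(0,\CC G)$ consists of stable sheaves, it is smooth, and it equals $Y_c$.
This proves $(b)$.
\end{proof}

\section{The graded Euler form and Etingof's conjecture}

In this section $t=1$ and $G=\Sen_n\ltimes\Gamma^n$, where $\Gamma\subset\SL_2(\CC)$ is a finite
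subgroup. We abbreviate $H=H_\kappa$.

\subsection{The conjecture}
Let $L_1,\dots,L_r$ be the simple objects of $\Rep(H)$. Let $h(q)$ be the $r\times r$ matrix
with the entries
$$h(q)_{ab}=\sum_i(-q)^i\dim\Ext^i_H(L_a,L_b).$$
For $\Gamma$ cyclic and integral charges, Shan and Vasserot identified the form $h(1)$ with a
restriction of the Shapovalov form of a Fock space \cite[sec.~5.3]{SV}.
The following was proposed in \cite[sec.~4.2]{E}.

\begin{conj}\label{conj:etingof}
The matrix $h(q)$ is invertible unless $q$ is a root of unity.
\end{conj}

We will deduce it from the formality statement in Theorem \ref{thm:main} and from a growth estimate.

\subsection{Reminder on wall-crossing functors}
For an algebra $\Ab$, let $\mathcal A_k$ be the category of finitely generated modules $M$ such
that $\Ab/\Ann(M)$ has Gelfand--Kirillov dimension at most $2k$. Put $\mathcal A_{-1}=0$.
The \emph{level} of $M$ is the least $k$ such that $M\in\mathcal A_k$.
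The next proposition collects known results.

\begin{prop}\label{prop:wallcrossing}
There is a filtered quantization $\Ab$ of $\CC[X]$, of finite global dimension and derived
equivalent to $H$, with the following properties.

(a) The Harish-Chandra $\Ab$-bimodules have finite length and are stable under the
functors $\Tor^\Ab_i$. There are finitely many simple ones.

(b) There is a bounded complex of $\Ab$-bimodules with Harish-Chandra homology such that the
derived tensor product with it is an autoequivalence $T$ of the derived category of $\Ab$.
For $M\in\mathcal A_k$ the modules $H_i(TM)$ lie in $\mathcal A_k$, they lie in $\mathcal A_{k-1}$ if
$i\neq 2(n-k)$, and the functor $H_{2(n-k)}T$ induces an autoequivalence of
$\mathcal A_k/\mathcal A_{k-1}$.
\end{prop}

\begin{proof}
By \cite[sec.~6]{GL}, the algebra $H$ is derived equivalent to a quantization, with some period
$\lambda$, of a symplectic resolution of $X$. Let $\eta$ be an ample class and let $m\gg0$.
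Let $\Ab$ and $\Ab^-$ be the algebras of global sections for the periods $\lambda+m\eta$ and
$\lambda-m\eta$. By the localization theorem of \cite[sec.~5.3]{BPW}, the algebra $\Ab$ has finite
global dimension and is derived equivalent to $H$.
It is the spherical subalgebra of a symplectic reflection algebra, and it is Morita equivalent to
the latter by \cite[thm.~5.5]{E}.

For the first sentence of $(a)$ see \cite[thm.~1.3]{L2} and \cite[sec.~2.4]{L3}.
By \cite[sec.~3.4]{L1}, the restriction functors embed the set of simple Harish-Chandra bimodules
with a given associated variety into the set of simple finite dimensional bimodules, equivariant
under a finite group, over the algebra of a parabolic subgroup. The latter set is finite by \cite{ES}.

The long wall-crossing functors from $\Ab$ to $\Ab^-$ and back are given by Harish-Chandra
bimodules. By \cite[sec.~3.1]{L3}, applied to the face $\{0\}$, both are perverse equivalences for the
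filtration by the level, with the shift $n-k$ in level $k$. Their composition $T$ satisfies $(b)$.
\end{proof}

\subsection{Proof of the conjecture}
Let $R$ be $H$ or $\Ab$, and let $L_R$ be the direct sum of the simple objects of $\Rep(R)$.
It is a perfect complex. For a complex $P$ of $R$-modules we set
\begin{equation}\label{eq:local}
\Pi_R(P)=\RHom_R(L_R,P)\otimes^{\mathbb L}_{\REnd_R(L_R)}L_R.
\end{equation}
By Morita theory, $\Pi_R$ is right adjoint to the inclusion of the localizing subcategory
generated by $\Rep(R)$. The cohomology of $\REnd_R(L_R)$ is zero in negative degrees and
semisimple in degree 0. So the reduced bar complex of a minimal model shows that $\Pi_R$ is
left $t$-exact.

We say that a complex $P$ has \emph{polynomial growth} if $\dim H^l(P)$ is bounded by a
polynomial in $|l|$. These complexes form a thick subcategory.

\begin{thm}\label{thm:etingof}
Conjecture \ref{conj:etingof} holds for all $\Gamma$, all $n$ and all parameters.
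\end{thm}

\begin{proof}
We start from the following lemma, which is proved below.

\begin{lemma}\label{lem:growth}
The complex $\Pi_\Ab(\Ab)$ has polynomial growth.
\end{lemma}

By \cite{R} we may assume that the derived equivalence between $H$ and $\Ab$, and its inverse,
are given by $\RHom$ from perfect complexes. Then they preserve the complexes with finite
dimensional cohomology and the complexes of polynomial growth. In particular they intertwine
$\Pi_H$ and $\Pi_\Ab$. The image of the module $H$ lies in the thick subcategory generated by $\Ab$.
Thus $\Pi_H(H)$ has polynomial growth.

Put $\Eb=\Ext^\bullet_H(L_H,L_H)$ and $\kb=\Eb^0=\CC^r$.
By Theorem \ref{thm:main}$(c)$ we may replace $\REnd_H(L_H)$ by $\Eb$ in (\ref{eq:local}).
The dg modules $\RHom_H(L_H,H)$ and $L_H$ have cohomology in a single degree, namely $2n$ and 0,
see Section \ref{sec:koszul}. For degree reasons their minimal models have no higher operations,
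and $\Eb$ acts on them through $\kb$. Each simple $\kb$-module occurs in both. Therefore
$$\sum_{l-i=m}\dim\Tor^\Eb_{i,l}(\kb,\kb)\leqslant\dim H^{2n+m}\bigl(\Pi_H(H)\bigr),$$
where $l$ is the internal degree. These groups vanish unless $0\leqslant i\leqslant l$.
Hence $\sum_i\dim\Tor^\Eb_{i,l}(\kb,\kb)$ is bounded by a polynomial in $l$.

The matrix $h(q)$ is the Hilbert series of $\Eb$ evaluated at $-q$.
The minimal graded resolution of $\kb$ shows that, in each entry of the power series $h(q)^{-1}$,
the coefficient of $q^l$ is at most $\sum_i\dim\Tor^\Eb_{i,l}(\kb,\kb)$ in absolute value.
So this series converges for $|q|<1$, and $\det h(q)$ has no zero in the open unit disc.

By Theorem \ref{thm:main}$(c)$ we have $h(q)=q^{2n}h(q^{-1})$, and $h(0)$ is the identity matrix.
Thus $\det h(q)$ is a monic polynomial with integer coefficients whose roots all lie on the unit
circle. By Kronecker's theorem they are roots of unity.
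\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:growth}]
Let $B$ be a simple Harish-Chandra bimodule, of level $k$ as a left module.
An autoequivalence of $\mathcal A_k/\mathcal A_{k-1}$ preserves the lattice of the subobjects which are
stable under a given set of endomorphisms, here the right multiplications.
So, by Proposition \ref{prop:wallcrossing}, the homology of $TB$ has exactly one bimodule
constituent of level $k$, in degree $2(n-k)$, and its other constituents have smaller levels.
As there are finitely many $B$, the number and the degrees of these other constituents are bounded.

Now iterate $T$. In the course of $m$ steps the level can drop at most $n$ times.
Hence there is a constant $C$ such that, for all $m\geqslant 0$,
\begin{itemize}
\item the homology of $T^m\Ab$ has at most $C(m+1)^n$ bimodule constituents,
\item those of positive level lie in homological degrees at most $(2n-2)m+C$.
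\end{itemize}
Thus $H^i(T^m\Ab)$ is finite dimensional for $i<-(2n-2)m-C$.
The functor $\Pi_\Ab$ is left $t$-exact, and it fixes the bounded complexes with finite dimensional
cohomology. Applying it to a truncation triangle, we get
\begin{equation}\label{eq:trunc}
H^i\bigl(\Pi_\Ab(T^m\Ab)\bigr)=H^i(T^m\Ab),\qquad i<-(2n-2)m-C.
\end{equation}

Next, the functor $T[-2n]$ restricts to an exact autoequivalence of $\mathcal A_0=\Rep(\Ab)$.
Hence $T$ commutes with $\Pi_\Ab$. Further $T$ has finite amplitude and commutes with filtered
colimits. So $T[-2n]$ preserves the length of each cohomology module of a complex with locally
finite cohomology. It follows that $H^l(\Pi_\Ab(\Ab))$ has the same length as
$H^{l-2nm}(\Pi_\Ab(T^m\Ab))$. It is zero if $l<0$. For $l\geqslant 0$, take the least $m$ such that
$2m>l+C$. Then (\ref{eq:trunc}) applies, and it bounds this length by a constant multiple of
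$(m+1)^n$. Since $\Rep(\Ab)$ has finitely many simple objects, the lemma follows.
\end{proof}

\end{document}
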